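\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\def\E{\mathbf E}\def\R{\mathbf R}\def\Z{\mathbf Z}\def\T{\mathbf T}
\def\one{\mathbf 1}\def\eps{\varepsilon}\def\d{\partial}
\def\CA{\mathcal A}\def\CB{\mathcal B}\def\CC{\mathcal C}\def\CD{\mathcal D}
\def\CE{\mathcal E}\def\CG{\mathcal G}\def\CH{\mathcal H}\def\CM{\mathcal M}
\def\CP{\mathcal P}\def\CS{\mathcal S}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}
\title{Triviality of the cubic wave equation\\ with free field initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
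\maketitle

\begin{abstract}
We study the defocusing cubic wave equation on the three-dimensional torus, started from the Gaussian free field truncated at frequency $N$. Without renormalisation, its solution is almost surely asymptotic to the initial condition multiplied by $\cos\bigl((\sqrt{12\pi N}-\frac32\pi^2)t\bigr)$. In particular, it tends to zero as a space-time distribution. The same happens, at a different frequency, for every non-negative counterterm that falls short of the Wick constant by a power of $N$. The result extends to all dimensions $d\ge3$ and to slightly rougher data.

The proof isolates a part of the linearised interaction which is of order one but has a small square. This is combined with an iteration in which translation invariance turns $L^2$ bounds into uniform bounds.
\end{abstract}

\section{Introduction}

A nonlinear equation with distribution-valued solutions is usually given a meaning by smoothing its input, subtracting a diverging counterterm, and passing to the limit. What happens if one does not subtract anything? The expected answer goes by the name of `triviality': the small scales generate a diverging coefficient which overwhelms the rest of the equation. Such a statement does not follow from the solution theory for the renormalised problem, since the two equations differ by an infinitely large term.

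The model result is due to Hairer, Ryser and Weber \cite{HRW}, who showed that the solutions to the two-dimensional Allen--Cahn equation with regularised white noise converge to zero. For wave equations in two dimensions, triviality was obtained in \cite{AHR} for bounded nonlinearities and in \cite{OOR} for the damped cubic equation. In three dimensions, Oh, Pocovnicu and Tzvetkov \cite{OPT} proved it for the cubic wave equation with Gaussian data of regularity above $-\frac14$. In both \cite{OOR} and \cite{OPT}, the law of the data is adapted to the cutoff, so as to be invariant for a linear equation with a diverging mass. We refer to \cite{OT} for other forms of probabilistic ill-posedness.

The physically natural data in three dimensions are given by the free field, which has regularity just below $-\frac12$. At this regularity, the renormalised dynamics (the hyperbolic $\Phi^4_3$ model) was constructed by Bringmann, Deng, Nahmod and Yue \cite{BDNY}. To our knowledge, the behaviour of the unrenormalised equation has remained open. We determine it here, without adapting the data to the cutoff.

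Let $d\ge3$ and equip $\T^d=(\R/2\pi\Z)^d$ with its normalised measure. We write $e_n(x)=e^{in\cdot x}$ and $\jb n=(1+|n|^2)^{1/2}$, and we denote by $P_L$ the projection onto frequencies $|n|\le L$. For $s>0$, set
\[
u_0=\sum_{n\in\Z^d}\jb n^{s-d/2}g_ne_n\;,\qquad
u_1=\sum_{n\in\Z^d}\jb n^{s+1-d/2}h_ne_n\;,
\]
where $(g_n)$ and $(h_n)$ are the Fourier coefficients of two independent real white noises, so that $\E|g_n|^2=\E|h_n|^2=1$. Then $u_0\in H^{-\alpha}$ precisely when $\alpha>s$, and the free field corresponds to $d=3$, $s=\frac12$. We consider the smooth solutions to
\begin{equation}\label{e:model}
\begin{gathered}
\d_t^2u_N+(1-\Delta)u_N+u_N^3=c_Nu_N\;,\\
(u_N,\d_tu_N)(0)=(P_Nu_0,P_Nu_1)\;.
\end{gathered}
\end{equation}
Wick ordering amounts to the choice $c_N=3\sigma_N^2$, where $\sigma_N^2=\sum_{|n|\le N}\jb n^{2s-d}$ is of order $N^{2s}$. We assume instead that, for large $N$,
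\begin{equation}\label{e:ass}
0\le c_N\le3\sigma_N^2-N^\gamma\qquad\text{for some}\quad\gamma>8(d+2)(2s-1)_+\;.
\end{equation}
Let $m_N\ge1$ be the solution to
\begin{equation}\label{e:gap}
m^2=1-c_N+3\sigma_N^2-\frac32\sum_{|n|\le N}\jb n^{2s-d}\,\frac{m^2-1}{m^2+|n|^2}\;.
\end{equation}
It exists and is unique, because the right hand side decreases with $m$ and exceeds $1$ at $m=1$. Our main result reads as follows.

\begin{theorem}\label{theo:main}
Let $d\ge3$ and $s>0$, and assume \eqref{e:ass}. Then $m_N\to\infty$ and the following holds almost surely. For every $T>0$, the solution $u_N$ exists on $[-T,T]$ for all large $N$, and
\[
\lim_{N\to\infty}\sup_{|t|\le T}\|u_N(t)-\cos(m_Nt)\,u_0\|_{H^{-\alpha}}=0
\]
for every $\alpha>s$. In particular, $u_N\to0$ as a space-time distribution. If $d=3$, $s=\frac12$ and $c_N=0$, then
\begin{equation}\label{e:freq}
m_N=\sqrt{12\pi N}-\tfrac32\pi^2+o(1)\;.
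\end{equation}
\end{theorem}

A quantitative version is given in Theorem~\ref{theo:rigor}.

\begin{remark}
The unrenormalised equation $c_N=0$ and its massless version $c_N=1$ satisfy \eqref{e:ass} whenever $0<s<\frac{4(d+2)}{8d+15}$. This threshold always exceeds $\frac12$. For $d=3$ it equals $\frac{20}{39}$, to be compared with $\frac14$ in \cite{OPT}.
\end{remark}

\begin{remark}
For $s\le\frac12$, every $\gamma>0$ is allowed. The counterterm that yields a non-trivial limit in \cite{BDNY}, where the nonlinearity is also truncated and the data are drawn from the Gibbs measure, is $3\sigma_N^2+O(\log N)$. Our condition thus approaches the renormalised regime to within any power of $N$.
\end{remark}

\begin{remark}
For $d\ge5$ the equation is energy-supercritical, and the existence of a smooth solution up to time $T$ is part of the claim.
\end{remark}

\subsection{Extensions and related problems}

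Being an almost sure statement, Theorem~\ref{theo:main} holds for every law of the data that is absolutely continuous with respect to ours. By the Cameron--Martin theorem, one can therefore add to $(u_0,u_1)$ any deterministic element of $H^{d/2-s}\times H^{d/2-s-1}$. For the free field, this is the energy space.

Several questions are not settled here. We do not expect our upper bound on $s$ to be optimal, since probabilistic scaling becomes critical only at $s=\frac34$, see \cite{BDNY}. We also do not treat the logarithmic case $s=0$, counterterms that exceed the Wick constant, or data drawn from the $\Phi^4_3$ measure, which is singular with respect to the free field. Finally, for the equation driven by white noise from deterministic data, the effective mass would depend on time, while our spaces are adapted to a constant mass.

\subsection{Structure of the article}

Section~\ref{sec:mot} interprets the result in terms of weakly nonlinear waves and explains both \eqref{e:gap} and the main difficulty. Section~\ref{sec:prel} contains bounds on lattice sums, on the linear propagator and on a few explicit random fields. The linearised equation is analysed in Section~\ref{sec:av}, and Theorem~\ref{theo:main} is proved in Section~\ref{sec:main}. The appendix recalls a bound on random matrices.

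\section{A motivation from thermal field theory}\label{sec:mot}

Take $d=3$, $s=\frac12$, $c_N=0$, and set $\lambda=1/N$. The field $\phi(t,x)=\sqrt\lambda\,u_N(\lambda t,\lambda x)$ solves
\[
\d_t^2\phi+(\lambda^2-\Delta)\phi+\lambda\phi^3=0
\]
on a torus of side $2\pi/\lambda$. Initially, its energy is equally distributed among the modes with wave number at most one. In physics, such a bath is expected to endow long waves with a `thermal mass' of order $\sqrt\lambda$, which is computed from a self-consistent gap equation \cite{DJ}. Theorem~\ref{theo:main} justifies this for the classical Hamiltonian dynamics over times of order $1/\lambda$, which is about $\lambda^{-1/2}$ periods. This is long enough to detect both terms of the frequency $\sqrt{12\pi\lambda}-\frac32\pi^2\lambda$.

\subsection{Heuristic explanation}

Suppose that $u$ remains close to a Gaussian field $z$ with variance close to a constant $\bar\sigma^2$. The leading part of $u^3$ is then $3\bar\sigma^2u$, so that $z$ should be a free wave with squared mass $m^2=1-c_N+3\bar\sigma^2$. Such a shift of the mass is also the starting point of \cite{HRW,OPT,OOR}. Our data are not invariant for this free evolution, so the variance of $z$ oscillates in time. Taking for $\bar\sigma^2$ its time average gives \eqref{e:gap}.

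One would now like to treat the potential $z^2-\bar\sigma^2$ as a small perturbation, but this fails at $s=\frac12$. A perturbation $v$ of $z$ changes the local average of $u^2$ by $2P_K(zv)$, where $1/K$ is the averaging scale. This changes the mass felt by $z$, and produces a term proportional to $zP_K(zv)$ in the equation for $v$. For $v=z$, the average is of order $N$, which shifts the phase of the modes $|n|\approx N$ by an amount of order one, however large $m$ is.

On the other hand, a slowly varying shift in the phase of a wave hardly affects the local average of its square. One can therefore expect that applying this mechanism \emph{twice} has a small effect. This is the content of Proposition~\ref{prop:av}, and it suffices to invert the linearised equation.

\section{Preliminary calculations}\label{sec:prel}

We fix $T>0$, assume \eqref{e:ass}, take $N$ large, and mostly drop it from the notation. Set
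\begin{gather*}
a_n=\jb n^{s-d/2}\one_{|n|\le N}\;,\qquad\omega_n=\sqrt{m^2+|n|^2}\;,\\
\Lambda=N^{(2s-1)_+}\;,\qquad K=m^{1/(d+2)}\;,\qquad\eps=\Lambda^4/K\;,
\end{gather*}
and write $\omega$ for the Fourier multiplier with symbol $\omega_n$. For the free field one has $\Lambda=1$. In general $a_n^2\lesssim\Lambda\jb n^{1-d}$, so that the sum in \eqref{e:gap} is $O(\Lambda m)$. It follows from \eqref{e:ass} that $s\le\frac{20}{39}$ and
\begin{equation}\label{e:param}
N^{\gamma/2}\lesssim m\lesssim N^s\;,\qquad\eps\lesssim N^{-\delta}\;,\qquad\Lambda^4\le K\le m^{1/5}\;,
\end{equation}
where $\delta=\frac\gamma{2(d+2)}-4(2s-1)_+>0$.

Let $z=\sum_nz_ne_n$ be the free wave with mass $m$ and the same data as $u_N$:
\[
z_n(t)=a_n\Bigl(g_n\cos t\omega_n+h_n\frac{\jb n}{\omega_n}\sin t\omega_n\Bigr)\;.
\]
With $b_n=a_n^2(m^2-1)/(2\omega_n^2)$, its covariance is
\begin{equation}\label{e:cov}
C_n(t,r)=\E z_n(t)z_{-n}(r)=(a_n^2-b_n)\cos((t-r)\omega_n)+b_n\cos((t+r)\omega_n)\;.
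\end{equation}
Hence $\E z(t,x)^2=\bar\sigma^2+\beta(t)$, where
\[
\bar\sigma^2=\sum_n(a_n^2-b_n)\;,\qquad\beta(t)=\sum_nb_n\cos2t\omega_n\;,
\]
and \eqref{e:gap} states that $m^2=1-c_N+3\bar\sigma^2$. Set $G_n(t)=\sin(t\omega_n)/\omega_n$ and define $If$, for all $t\in\R$, by
\[
(If)_n(t)=\int_0^T\one_{r<t}\,G_n(t-r)f_n(r)\,dr\;.
\]
As in \cite{Bou96,DPD}, we write $u=z+F$. On $[0,T]$, equation \eqref{e:model} then becomes $R(F)=0$, where
\begin{equation}\label{e:R}
R(F)=F+I\bigl((z+F)^3-3\bar\sigma^2(z+F)\bigr)\;.
\end{equation}

\begin{notation}
We write $\|\cdot\|$ for the norm of $L^2(\T^d)$ and for operator norms, and $\|\cdot\|_\infty$ for the supremum over $[0,T]\times\T^d$. For a random variable $Z\ge0$ and a deterministic $B$, we write $Z\prec B$ if $(\E Z^p)^{1/p}\le C_{p,\kappa}N^\kappa B$ for all $p\ge1$ and $\kappa>0$, uniformly in parameters such as times, frequencies and signs. Such bounds can be multiplied, and they are preserved by taking the maximum of polynomially many variables. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-A})$ for every $A$.
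\end{notation}

Let $\xi=(\xi_j)$ be the coordinates of $\sum_{|n|\le N}g_ne_n$ and $\sum_{|n|\le N}h_ne_n$ in the real orthonormal basis of sines and cosines. They are independent standard Gaussians. We write $\d_j=\d/\d\xi_j$, and we attach to $j$ a frequency $n_j$ of its basis function in such a way that every frequency occurs twice.

We use the following standard facts \cite{Jan,Nua}. For a Hilbert-valued polynomial $F$ of bounded degree in $\xi$, all moments of $\|F\|$ are comparable (hypercontractivity), and
\begin{equation}\label{e:poinc}
\E\|F-\E F\|^2\le\sum_j\E\|\d_jF\|^2\lesssim\E\|F\|^2\;.
\end{equation}
If the $F_j$ are such polynomials, then
\begin{equation}\label{e:skor}
\E\Bigl\|\sum_j(\xi_j-\d_j)F_j\Bigr\|^2\lesssim\sum_j\E\|F_j\|^2\;.
\end{equation}
Finally, if each $\zeta^i$ stands for either $g$ or $h$, then Wick products satisfy
\begin{equation}\label{e:wick}
\E\Bigl\|\sum c_{p_1\dots p_\ell}\,\wick{\zeta^1_{p_1}\cdots\zeta^\ell_{p_\ell}}\Bigr\|^2\le\ell!\sum\|c_{p_1\dots p_\ell}\|^2\;.
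\end{equation}
We apply this after splitting $z_p(t)$ into four terms of the form $c_p\zeta_pe^{\pm it\omega_p}$ with $|c_p|\le a_p$.

\subsection{Lattice sums}

\begin{lemma}\label{lem:sums}
Uniformly in $k\in\Z^d$, $\mu\in\R$, $L\ge1$ and the signs, one has
\begin{gather}
\sum_{|p-k|\le L}a_p^2\lesssim\Lambda L\;,\qquad
\sum_p\frac{a_p^2}{\jb{k-p}}\prec\Lambda\;,\qquad
\sum_pa_p^2a_{k-p}^2\lesssim\frac{\Lambda^2}{\jb k^{d-2}}\;,\label{e:s0}\\
\sum_{|\omega_p-\mu|\le L}\frac{a_p^2}{\omega_p}\lesssim\Lambda\sqrt{L/m}\qquad\text{if }L\le m\;,\label{e:s1}\\
\sum_p\frac{a_p^2}{\omega_{k-p}\,\jb{\omega_{k-p}\pm\omega_p-\mu}}\prec\frac\Lambda{\jb k}\;,\label{e:s2}\\
\sum_{p,q}\frac{a_p^2a_q^2}{\omega_{k-p-q}\,\jb{\omega_{k-p-q}\pm\omega_p\pm\omega_q-\mu}}\prec\Lambda^2\;.\label{e:s3}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{e:s0} are the usual convolution estimates for $\jb p^{1-d}$, the last one requiring $d\ge3$. For \eqref{e:s1}, let $\bar\omega\ge m$ be the smallest value of $\omega_p$ in the sum. Then $|p|^2$ ranges over an interval of length at most $8L\bar\omega$, so $p$ lies in an annulus of width $\sqrt{8L\bar\omega}$. The sum is therefore $O(\Lambda\sqrt{L\bar\omega}/\bar\omega)$.

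For $k=0$, \eqref{e:s2} follows from \eqref{e:s0}, so let $k\ne0$. The values of $\omega_{k-p}\pm\omega_p$ lie in an interval of length $4N$. At the cost of a factor $\log N$, it thus suffices to sum $a_p^2/\omega_{k-p}$ over those $p$ for which this value lies in a given unit interval. Since $p\mapsto\omega_p$ is $1$-Lipschitz and at least $1$, this sum is bounded by a multiple of
\[
\Lambda\int_{|p|\le2N}\frac{\jb p^{1-d}}{\omega_{k-p}}\,\one_{|\omega_{k-p}\pm\omega_p-\mu'|\le C}\,dp
\]
for some $\mu'$. Let $r=|p|$, let $\vartheta$ be the angle between $p$ and $k$, and set $w=\omega_{k-p}$. For fixed $r$ one has $w\,dw=r|k|\sin\vartheta\,d\vartheta$, so that the volume element satisfies
\[
r^{d-1}\sin^{d-2}\vartheta\,dr\,d\vartheta\le|k|^{-1}r^{d-2}\,w\,dr\,dw\;.
\]
For fixed $r$, the indicator confines $w$ to an interval of bounded length. The integral is thus $O(|k|^{-1}\log N)$, which proves \eqref{e:s2}. To obtain \eqref{e:s3}, sum over $p$ using \eqref{e:s2} and then over $q$ using \eqref{e:s0}.
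\end{proof}

Bounding $\one_{[0,T]}$ by a smooth bump function and expanding the square shows that, for any real frequencies $\varphi_p$,
\begin{equation}\label{e:exp}
\int_0^T\Bigl|\sum_pc_pe^{it\varphi_p}\Bigr|^2dt\lesssim\Bigl(\sum_p|c_p|\Bigr)\sup_\mu\sum_{|\varphi_p-\mu|\le1}|c_p|\;.
\end{equation}
Since $\sum_nb_n\lesssim\Lambda m$ and $b_n\le ma_n^2/\omega_n$, it follows from \eqref{e:s1} that
\begin{equation}\label{e:beta}
\|\beta\|_{L^2([0,T])}\lesssim\Lambda m^{3/4}\;.
\end{equation}

\subsection{Linear propagator}

We use a variant of Bourgain's spaces \cite{Bou93}. For a function $v$ on $\R\times\T^d$, let $\tilde v(\tau,n)$ be the unitary Fourier transform of $e^{-t}v$, and let $X$ be the Hilbert space with norm
\[
\|v\|_X^2=\sum_n\int_\R\Theta(\tau,n)|\tilde v(\tau,n)|^2\,d\tau\;,\qquad
\Theta(\tau,n)=\jb{\tau-\omega_n}\jb{\tau+\omega_n}\;.
\]
Let also $\CH=L^2([0,T]\times\T^d,e^{-2t}dt\,dx)$, with scalar product $(\cdot,\cdot)$. The weight $\Theta$ is the modulus of the symbol of $(\d_t+1)^2+\omega^2$, and $\Theta\ge\omega_n$. Consequently,
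\begin{equation}\label{e:dual}
\|If\|_X=\sup_{\|\phi\|_X\le1}|(f,\phi)|\le\|\omega^{-1/2}f\|_\CH\;,\qquad
\|\omega^{1/2}v\|_\CH\le\|v\|_X\;.
\end{equation}
If $f$ equals either $e^{i\mu t}e_n$ or $e^{t+i\mu t}e_n$, then
\begin{equation}\label{e:mode}
\|If\|_X^2\lesssim\int_\R\frac{d\tau}{\Theta(\tau,n)\jb{\tau-\mu}^2}\lesssim\sum_\pm\frac1{\omega_n\jb{\omega_n\pm\mu}}\;.
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $\kappa\in(0,\frac12)$ and let $\nu$ be the finite measure $\jb\mu^{-1-2\kappa}d\mu$. Every $v\in X$ can be written as
\[
v(t)=\sum_\pm\int e^{t+i\mu t\pm it\omega}\,\omega^{\kappa-\frac12}f_\pm(\mu)\,\nu(d\mu)\;,\qquad
\sum_\pm\int\|f_\pm\|^2d\nu\lesssim\|v\|_X^2\;,
\]
where the $f_\pm$ contain only spatial frequencies present in $v$. In particular,
\begin{equation}\label{e:embed}
\sup_{t\in[0,T]}\|\omega^{\frac12-\kappa}v(t)\|\lesssim\|v\|_X\;.
\end{equation}
\end{lemma}

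\begin{proof}
Split the Fourier inversion formula according to the sign of $\tau$, and substitute $\tau=\mu\pm\omega_n$ on $\{\pm\tau>0\}$. On this set, $\Theta=\jb\mu\jb{|\tau|+\omega_n}\ge\jb\mu^{1+2\kappa}\omega_n^{1-2\kappa}$.
\end{proof}

The less singular potentials will be controlled by the quantity
\[
[W]=\sum_{L\in\{m,2m,4m,\dots\}}(mL)^{-1/2}\|P_LW\|_\infty\;.
\]

\begin{lemma}\label{lem:mult}
If $W$ has bounded spatial frequencies, then $\|I(Wv)\|_X\lesssim[W]\,\|v\|_X$.
\end{lemma}

\begin{proof}
Write $W=P_mW+\sum_L(P_{2L}-P_L)W$ and consider $(Wv,\phi)$. By \eqref{e:dual}, the first term contributes at most $m^{-1}\|P_mW\|_\infty\|v\|_X\|\phi\|_X$. For $W_L=(P_{2L}-P_L)W$, we have
\[
(W_Lv,\phi)=\bigl(W_L(1-P_{L/2})v,\phi\bigr)+\bigl(W_LP_{L/2}v,(1-P_{L/2})\phi\bigr)\;,
\]
and both terms are $O((mL)^{-1/2}\|W_L\|_\infty\|v\|_X\|\phi\|_X)$.
\end{proof}

\subsection{Stochastic objects}

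Let $\CP$ be the class of random fields built from $z$, $\bar\sigma^2$ and $\beta$ by a bounded number of the following operations: linear combinations with bounded coefficients, products, the operator $I$, and spatial Fourier multipliers with bounded symbols. A field $F\in\CP$ has spatial frequencies $O(N)$ and is a polynomial of bounded degree in $\xi$. Its law is invariant under spatial translations, and its $C^1$ norm on $[0,T]\times\T^d$ is at most $N^C(1+|\xi|)^C$. The next observation takes the place of Strichartz estimates.

\begin{lemma}\label{lem:up}
Let $F\in\CP$ and $B\ge N^{-C}$. If $\|F(t)\|\prec B$ uniformly in $t\in[0,T]$, then $\|F\|_\infty\prec B$. If $\|P_LF(t)\|\prec B\sqrt{mL}$ uniformly in $t$ and $L\ge m$, then $[F]\prec B$.
\end{lemma}

\begin{proof}
By translation invariance, $\E|F(t,x)|^2=\E\|F(t)\|^2$, so that $|F(t,x)|\prec B$ by hypercontractivity. This bound persists for the maximum over a grid of mesh $N^{-A}$. For $A$ large, the $C^1$ bound extends it to all points. For the second claim, apply the first one to $P_LF$. Only $O(\log N)$ values of $L$ satisfy $P_LF\ne F$, and the others contribute a geometric series.
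\end{proof}

In particular, \eqref{e:s0} gives $\|P_Lz\|_\infty\prec\sqrt{\Lambda L}$ for $L\ge1$.

\begin{lemma}\label{lem:z}
For $L\ge m$, there is a random variable $Z_L\prec\sqrt{\Lambda L/m}$ such that $\|P_L(z(t)f)\|\le Z_L\|\omega^{1/2}f\|$ for all $f$ and all $t\in[0,T]$.
\end{lemma}

\begin{proof}
The part $P_{2L}z$ contributes $m^{-1/2}\|P_{2L}z\|_\infty$ to $Z_L$. The rest of $z$ is the sum of $O(\log N)$ terms $(P_{2M}-P_M)z$ with $M\ge2L$. Such a term only interacts with frequencies $|n|>M/2$ of $f$, so it contributes at most $(M/2)^{-1/2}\|(P_{2M}-P_M)z\|_\infty\prec\sqrt\Lambda$.
\end{proof}

We now set
\[
V=\wick{z^2}=z^2-\bar\sigma^2-\beta\;,\qquad y=I(\wick{z^3})=I\bigl(z^3-3(\bar\sigma^2+\beta)z\bigr)\;.
\]
The field $-y$ is our first approximation to $F$.

\begin{proposition}\label{prop:y}
One has $\|y\|_\infty\prec\Lambda^{3/2}$, $[zy]\prec\Lambda^2m^{-1/2}$ and $\|R(-y)\|_X\prec\Lambda^{3/2}m^{3/4}$.
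\end{proposition}

\begin{proof}
By \eqref{e:wick} and \eqref{e:mode},
\[
\E\|\omega^{-1/2}y\|_X^2\lesssim\sum_\pm\sum_n\sum_{p+q+\ell=n}\frac{a_p^2a_q^2a_\ell^2}{\omega_n^2\,\jb{\omega_n\pm\omega_p\pm\omega_q\pm\omega_\ell}}\;.
\]
By symmetry, we may restrict the sum to $|\ell|\ge|n|/3$, where $a_\ell^2\omega_\ell\lesssim\Lambda\jb n^{1-d}\omega_n$. Applying \eqref{e:s3} and summing over $|n|\le3N$, we obtain
\begin{equation}\label{e:y}
\|\omega^{-1/2}y\|_X\prec\Lambda^{3/2}\;.
\end{equation}
The first claim follows from \eqref{e:embed} and Lemma~\ref{lem:up}.

To handle products with $z$, we write $zF=\CD^*F+\CD F$, where
\[
\CD F=\sum_j\d_jz\,\d_jF\;,\qquad\CD^*F=\sum_j(\xi_j-\d_j)(F\d_jz)\;.
\]
If $F$ has bounded degree, \eqref{e:skor} shows that $\E|(\CD^*F)_k|^2\lesssim\sum_na_{k-n}^2\E|F_n|^2$ at each fixed time. Hence, by \eqref{e:s0},
\begin{equation}\label{e:D}
\E\|P_L\CD^*F\|^2\lesssim\Lambda L\,\E\|F\|^2\;,\qquad
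\E\|\omega^{-1/2}\CD^*F\|^2\prec\Lambda\,\E\|F\|^2\;.
\end{equation}
Introducing the kernel
\begin{equation}\label{e:Gamma}
\Gamma_k(t,r)=\sum_pC_p(t,r)G_{k-p}(t-r)\;,
\end{equation}
and using $\d_j\wick{z^3}=3V\d_jz$ and $\d_jV=2z\,\d_jz$, we find
\begin{align*}
(\CD y)_k(t)&=3\int_0^t\Gamma_k(t,r)V_k(r)\,dr\;,\\
(\CD^2y)_k(t)&=6\int_0^t\sum_{p,q}C_p(t,r)C_q(t,r)G_{k-p-q}(t-r)\,z_k(r)\,dr\;.
\end{align*}
By \eqref{e:s2}, $|\int_0^t\Gamma_k(t,r)e^{i\mu r}dr|\prec\Lambda/\jb k$ for all $\mu$. Together with \eqref{e:wick} and \eqref{e:s0}, this gives $\E|(\CD y)_k|^2\prec\Lambda^4\jb k^{-d}\one_{|k|\le2N}$. In the same way, \eqref{e:s3} gives $\E|(\CD^2y)_k|^2\prec\Lambda^4a_k^2$. Therefore
\begin{equation}\label{e:Dy}
\|\CD y(t)\|\prec\Lambda^2\;,\qquad\|\omega^{-1/2}\CD^2y(t)\|\prec\Lambda^{5/2}\;.
\end{equation}
In particular $\|P_L(zy)(t)\|\prec\Lambda^2\sqrt L$, and the second claim follows from Lemma~\ref{lem:up}.

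For the last claim, we expand
\[
R(-y)=I\bigl(3\beta z-3\beta y-3Vy+3zy^2-y^3\bigr)\;.
\]
Since $\sup_t\|\omega^{-1/2}z(t)\|\prec\sqrt\Lambda$, it follows from \eqref{e:dual} and \eqref{e:beta} that the first term is $\prec\Lambda^{3/2}m^{3/4}$ in $X$. Similarly, the second term is $\prec\Lambda^{5/2}m^{1/4}$ and the last one is $\prec\Lambda^{9/2}$. For the two remaining terms, we use the identities
\[
zy^2=\CD^*(y^2)+2y\,\CD y\;,\qquad Vy=(\CD^*)^2y+2\CD^*\CD y+\CD^2y\;.
\]
By \eqref{e:dual}, \eqref{e:D} and \eqref{e:Dy}, all the terms on the right contribute $\prec\Lambda^{7/2}$, except possibly $(\CD^*)^2y$.

This term is the projection of $Vy$ onto the fifth Wiener chaos. Symmetrising a kernel decreases its norm, so that
\[
\E\|I((\CD^*)^2y)\|_X^2\le10\,\E\|I(V'y)\|_X^2\;,
\]
where $V'$ is a copy of $V$ independent of $y$. For deterministic $v=e^{t+i\mu t\pm it\omega}f$, the bounds \eqref{e:wick}, \eqref{e:mode} and \eqref{e:s3} give $\E\|I(V'v)\|_X^2\prec\Lambda^2\|f\|^2$. We now condition on $y$, apply Lemma~\ref{lem:transfer} to $\omega^{-1/2}y$, and use \eqref{e:y}. This yields $\|I((\CD^*)^2y)\|_X\prec\Lambda^{5/2}$. By \eqref{e:param}, all these contributions are at most $\Lambda^{3/2}m^{3/4}$.
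\end{proof}

\section{Averaging results}\label{sec:av}

We now show that the potential $V$ acts, up to a small error, through local averages only. Define $\CA\colon X\to\CH$, $\CB\colon\CH\to X$ and $\CE\colon X\to X$ by
\[
\CA v=P_K(zv)\;,\qquad\CB\rho=I(zP_K\rho)\;,\qquad\CE=6\CB\CA\;.
\]
Since $K\le m$, Lemma~\ref{lem:z} and \eqref{e:dual} show that
\begin{equation}\label{e:AB}
\|\CB\|=\|\CA\|\prec\sqrt\Lambda\;,\qquad\|\CE\|\prec\Lambda\;.
\end{equation}

\begin{proposition}\label{prop:av}
As operators on $X$, one has
\[
\|3I(V\,\cdot\,)-\CE\|\prec\Lambda/K\;,\qquad\|\CE^2\|\prec\Lambda^2/K\;.
\]
\end{proposition}

The second bound is an immediate consequence of \eqref{e:AB} and the following lemma. The symmetrisation in its proof is a version of the `sine cancellation' of \cite{GKO,BDNY}.

\begin{lemma}\label{lem:AB}
As an operator on $\CH$, one has $\|\CA\CB\|\prec\Lambda/K$.
\end{lemma}

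\begin{proof}
The kernel of $\CA\CB$ from $(r,k')$ to $(t,k)$ is supported on $r<t$ and $|k|,|k'|\le K$, where it equals
\[
\sum_nz_{k-n}(t)\,G_n(t-r)\,z_{n-k'}(r)\;.
\]
Its mean is $\one_{k=k'}\Gamma_k(t,r)$. By \eqref{e:wick} and \eqref{e:s0}, its variance is $O(\Lambda^2m^{-2}\jb{k-k'}^{2-d})$. The squared Hilbert--Schmidt norm of the centred part is therefore $\prec\Lambda^2m^{-2}K^{d+2}=\Lambda^2/m$. It remains to show that $\|\Gamma_k\|_{L^2([0,T]^2)}\prec\Lambda/K$ for $|k|\le K$.

Since $C_p=C_{-p}$, we can replace $G_{k-p}$ by $\frac12(G_{p+k}+G_{p-k})$ in \eqref{e:Gamma}. The Hessian of $p\mapsto\omega_p$ is bounded by $1/m$. Setting $\vartheta_p=k\cdot p/\omega_p$, we thus have $|\vartheta_p|\le K$ and $\omega_{p\pm k}=\omega_p\pm\vartheta_p+O(K^2/m)$. It follows that
\[
\Gamma_k(t,r)=\sum_p\frac{C_p(t,r)}{\omega_p}\sin((t-r)\omega_p)\cos((t-r)\vartheta_p)+O\Bigl(\frac{K^2}m\sum_p\frac{a_p^2}{\omega_p}\Bigr)\;,
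\]
and the error term is $\prec\Lambda/K$. By \eqref{e:cov},
\[
2C_p(t,r)\sin((t-r)\omega_p)=(a_p^2-b_p)\sin(2(t-r)\omega_p)+b_p(\sin2t\omega_p-\sin2r\omega_p)\;.
\]
The main term therefore splits into a bounded number of pieces. Each of them is, in at least one of the variables $t$ and $r$, an exponential sum with frequencies $\pm2\omega_p\pm\vartheta_p$ and coefficients bounded by $a_p^2/\omega_p$. If such a frequency lies within distance $1$ of $\mu$, then $\omega_p$ lies within distance $K$ of $\pm\mu/2$. By \eqref{e:exp} and \eqref{e:s1}, the $L^2$ norm of the main term is $\prec\Lambda(K/m)^{1/4}$. This is at most $\Lambda/K$, since $K^5\le m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:av}]
Only the first bound remains. Set $\theta=1-\one_{|n'+p|\le K}-\one_{|n'+q|\le K}$ and define
\[
(V^\sharp v)_n=\sum_{n'+p+q=n}\theta\;\wick{z_pz_q}\;v_{n'}\;.
\]
We then have the identity
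\[
Vv=V^\sharp v+2zP_K(zv)-2\sum_n\Bigl(\sum_{|n+p|\le K}C_p(t,t)\Bigr)v_ne_n\;.
\]
By \eqref{e:s0} and \eqref{e:dual}, the last term contributes an operator of norm $O(\Lambda K/m)$. It thus suffices to show that the form $(V^\sharp v,\phi)$ has norm $\prec\Lambda/K$ on $X\times X$.

If $v$ has only frequencies above $N^8$, then $V^\sharp v=Vv$, and the form is bounded by $N^{-4}\|V\|_\infty\prec N^{-2}$. We can therefore assume that all frequencies of $v$ and $\phi$ are at most $2N^8$. The factors $\omega^\kappa$ in Lemma~\ref{lem:transfer} are then harmless. By that lemma and the inequalities of Cauchy--Schwarz and Minkowski, it is enough to consider
\[
v=e^{t+i\mu't\pm it\omega}\omega^{-1/2}f'\;,\qquad\phi=e^{t+i\mu t\pm it\omega}\omega^{-1/2}f\;,
\]
and to bound the moments of the norm of the resulting form in $(f',f)$, uniformly in $\mu$ and $\mu'$. Its matrix is a sum of sixteen matrices of the type considered in Proposition~\ref{prop:matrix}, with coefficients satisfying
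\[
|H_{nn'pq}|\lesssim\one_{n=n'+p+q}\,\frac{|\theta|\,a_pa_q}{\sqrt{\omega_n\omega_{n'}}\,\jb\varphi}\;,\qquad
\varphi=\mu'-\mu\pm\omega_n\pm\omega_{n'}\pm\omega_p\pm\omega_q\;.
\]
We estimate the four norms in that proposition.

The rows of the matrix $n'pq\to n$ have disjoint supports, so that \eqref{e:s3} gives
\[
\|H\|_{n'pq\to n}^2=\sup_n\sum_{n',p,q}|H_{nn'pq}|^2\prec\Lambda^2/m\;.
\]
The same bound holds for $n'\to npq$, by exchanging the roles of $n$ and $n'$.

The matrix $n'p\to nq$ is block diagonal, with blocks indexed by $k=n'+p=n-q$. The entries of the $k$th block are bounded by a multiple of $x_px'_q|\theta|\jb\varphi^{-1}$, where $x_p^2=a_p^2/\omega_{k-p}$ and $(x'_q)^2=a_q^2/\omega_{k+q}$. By Schur's test with the weights $x$ and $x'$, the squared norm of this block is at most a multiple of
\[
\Bigl(\sup_q\sum_p\frac{|\theta|\,x_p^2}{\jb\varphi}\Bigr)\Bigl(\sup_p\sum_q\frac{|\theta|\,(x'_q)^2}{\jb\varphi}\Bigr)\;.
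\]
If $|k|>K$, both factors are $\prec\Lambda/K$ by \eqref{e:s2}. If $|k|\le K$, then $|\theta|=\one_{|k-p+q|\le K}$, and both factors are $O(\Lambda K/m)$ by \eqref{e:s0}. This last case is the reason for subtracting $\CE$. The matrix $n'q\to np$ is treated by exchanging $p$ and $q$. All four norms are thus $\prec\Lambda/K$, as required.
\end{proof}

The derivative of $R$ at $F$ is $1+\CM_F$, where
\[
\CM_Fv=3I\bigl(((z+F)^2-\bar\sigma^2)v\bigr)\;.
\]
We write $\CS_F=\CM_F-\CE$.

\begin{corollary}\label{cor:lin}
If $F=-y+w$ with $w\in\CP$ and $\|w\|_X\prec\Lambda^{5/2}m^{3/4}$, then $\|\CS_F\|\prec\Lambda^3/K$.
\end{corollary}

\begin{proof}
We have
\[
(z+F)^2-\bar\sigma^2=V+\beta-2zy+2zw+F^2\;.
\]
The term $V$ is covered by Proposition~\ref{prop:av}. By \eqref{e:beta}, \eqref{e:dual} and \eqref{e:embed}, the operator $I(\beta\,\cdot\,)$ has norm $\prec\Lambda m^{-1/4}$. For the other terms we use Lemma~\ref{lem:mult}, and we already know that $[zy]\prec\Lambda^2m^{-1/2}$.

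Since $w$ has frequencies $O(N)$, \eqref{e:embed} gives $\|\omega^{1/2}w(t)\|\prec\Lambda^{5/2}m^{3/4}$. Lemmas~\ref{lem:z} and~\ref{lem:up} then yield $[zw]\prec\Lambda^3m^{-1/4}$. Lemma~\ref{lem:up} also gives $\|F\|_\infty\prec\Lambda^{5/2}m^{1/4}$, and hence $[F^2]\prec\Lambda^5m^{-1/2}$. By \eqref{e:param}, each of these bounds is at most $\Lambda^3/K$.
\end{proof}

\section{Proof of the main result}\label{sec:main}

Let $\Pi_L$, $L\in\{1,2,4,\dots\}$, be the usual Littlewood--Paley blocks, and let $\|f\|_{\CC^{-s}}=\sup_LL^{-s}\|\Pi_Lf\|_{L^\infty}$. We will deduce Theorem~\ref{theo:main} from the following statement, in which $\delta$ is the exponent from \eqref{e:param}.

\begin{theorem}\label{theo:rigor}
Assume \eqref{e:ass} and let $T,\kappa>0$. With overwhelming probability, the smooth solution to \eqref{e:model} exists on $[0,T]$ and satisfies
\[
\sup_{t\in[0,T]}\|u_N(t)-z(t)\|_{\CC^{-s}}\le N^{\kappa-\delta}\;.
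\]
\end{theorem}

We first construct very accurate approximate solutions and then compare them with the true solution, a strategy also used in wave kinetic theory \cite{CG,DH}. In order to use Lemma~\ref{lem:up}, the approximations have to be polynomials in $\xi$. We therefore use $1-\CE$ as an approximate inverse of the derivative of $R$, and set
\[
F_0=-y\;,\qquad F_{J+1}=F_J-(1-\CE)R(F_J)\;.
\]
For every fixed $J$, the field $F_J$ is real, belongs to $\CP$, and is an odd function of $\xi$. From now on, multiplicative constants may depend on $J$.

\begin{proposition}\label{prop:iter}
For every $J\ge0$, one has
\[
\|R(F_J)\|_X\prec\eps^J\Lambda^{3/2}m^{3/4}\;,\qquad\|F_J+y\|_X\prec\Lambda^{5/2}m^{3/4}\;.
\]
\end{proposition}

\begin{proof}
The case $J=0$ is Proposition~\ref{prop:y}. If both bounds hold for $J$, then the second one holds for $J+1$ by \eqref{e:AB}. Corollary~\ref{cor:lin} thus applies uniformly on the segment from $F_J$ to $F_{J+1}$. Writing $\bar\CS$ for the average of $\CS_F$ over this segment, we have
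\begin{align*}
R(F_{J+1})&=R(F_J)-(1+\CE+\bar\CS)(1-\CE)R(F_J)\\
&=\bigl(\CE^2-\bar\CS(1-\CE)\bigr)R(F_J)\;.
\end{align*}
By Proposition~\ref{prop:av}, Corollary~\ref{cor:lin} and \eqref{e:AB}, the operator in the last line has norm $\prec\Lambda^4/K=\eps$.
\end{proof}

For a given $J$, we abbreviate $F=F_J$, $\CM=\CM_F$ and $\CS=\CS_F$. The event
\[
\Omega_N=\bigl\{\|\CE^2\|+\|\CS\|(1+\|\CE\|)\le\tfrac12\bigr\}
\]
has overwhelming probability. On $\Omega_N$, both $(1+\CM)(1-\CE)$ and $(1-\CE)(1+\CM)$ are within distance $\frac12$ of the identity. Hence $1+\CM$ is invertible on $X$, and
\begin{equation}\label{e:inv}
\one_{\Omega_N}\|(1+\CM)^{-1}\|\le2(1+\|\CE\|)\prec\Lambda\;.
\end{equation}

\begin{proposition}\label{prop:stab}
Let $Y=C([0,T],H^d)$ and $A>0$. If $J$ is sufficiently large then, with overwhelming probability, $u_N$ exists on $[0,T]$ and $\|u_N-z-F_J\|_Y\le N^{-A}$.
\end{proposition}

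\begin{proof}
Set $U=z+F$. We have $\|U\|_\infty\prec\sqrt{\Lambda N}+\Lambda^{5/2}m^{1/4}\lesssim N^{2/3}$, and $U$ has frequencies $O(N)$. By Bernstein's inequality, the event
\[
\Omega_N\cap\Bigl\{\|\CE\|\le N\;,\ \sup_{t\le T}\|U(t)\|_{C^d}\le N^{d+1}\Bigr\}
\]
has overwhelming probability. We work on this event. In the rest of the proof, the exponents $C$ do not depend on $J$ or $A$.

The operator $\CM$ is of Volterra type, so $1+\CM$ is invertible on $Y$. We claim that its inverse has norm at most $N^C$. Indeed, let $(1+\CM)\rho=f$ in $Y$. Then $\CM\rho$ belongs to $X$ and satisfies $(1+\CM)\CM\rho=\CM f$. By \eqref{e:inv}, \eqref{e:dual} and \eqref{e:embed}, it follows that $\sup_t\|\rho(t)\|\le N^C\|f\|_Y$. Since $I$ gains one derivative, we also have, for integers $0\le\ell<d$,
\[
\sup_t\|\rho(t)\|_{H^{\ell+1}}\le\|f\|_Y+N^C\sup_t\|\rho(t)\|_{H^\ell}\;,
\]
and the claim follows by induction on $\ell$.

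Now $U+\rho$ solves \eqref{e:model} on $[0,T]$ if and only if
\[
\rho=-(1+\CM)^{-1}\bigl(R(F)+I(3U\rho^2+\rho^3)\bigr)\;.
\]
Since $Y$ is an algebra, the right hand side has Lipschitz constant at most $N^{C-A}$ on the ball of radius $N^{-A}$. We may increase $A$ so that this is less than $\frac12$. Moreover $\|R(F)\|_Y\lesssim N^d\|R(F)\|_X$. By Proposition~\ref{prop:iter}, for $J$ large the value of the right hand side at $\rho=0$ has norm at most $\frac12N^{-A}$ with overwhelming probability. The contraction principle then gives a solution in that ball. Solutions in $Y$ are unique and propagate higher regularity, so it coincides with $u_N$.
\end{proof}

The bounds obtained so far do not show that the low modes of $F_J$ are small. For this, we use Gaussian concentration in the form of the Poincar\'e inequality.

\begin{proposition}\label{prop:conc}
If $J$ is sufficiently large, then $\sup_{t\le T}\|F_J(t)\|_{\CC^{-s}}\prec\eps$.
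\end{proposition}

\begin{proof}
Since $F$ is odd in $\xi$, it has mean zero. By Lemma~\ref{lem:up} and \eqref{e:poinc}, it suffices to show that
\begin{equation}\label{e:goal}
\E\sum_j\|\Pi_L\d_jF(t)\|^2\prec\eps^2L^{2s}\;,
\end{equation}
uniformly in $t\in[0,T]$ and $L\lesssim N$. The sum is $\prec N^C$ for some $C$, so the complement of $\Omega_N$ contributes negligibly. Fix $\psi\in C_c^\infty(\R)$ equal to $1$ on $[0,T]$. Differentiating \eqref{e:R}, we find that on $\Omega_N$
\[
\d_jF=(1+\CM)^{-1}\bigl(\d_j(R(F))-\CE(\psi\d_jz)-\CS(\psi\d_jz)\bigr)\;.
\]
We consider the three terms in turn, using \eqref{e:inv} and \eqref{e:embed} each time. The first one is negligible for large $J$, by Proposition~\ref{prop:iter} and the second inequality in \eqref{e:poinc}.

For the second term, \eqref{e:s0} gives
\[
\sum_j\|\CA(\psi\d_jz)\|_\CH^2\le\int_0^T\sum_{|k|\le K}\sum_pa_p^2\,|z_{k-p}(r)|^2\,dr\prec\Lambda^2K^2\;.
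\]
By \eqref{e:AB}, its contribution to \eqref{e:goal} is $\prec m^{-1}\Lambda^5K^2\le\eps^2$.

For the third term, write $\psi\d_jz=\lambda_jv_j$ with $\lambda_j^2=a_{n_j}^2\omega_{n_j}$. Each $v_j$ involves only the frequencies $\pm n_j$, and $\Theta(\mu\pm\omega_n,n)\lesssim\omega_n\jb\mu^2$. Hence $\|\sum_j\eta_jv_j\|_X\lesssim|\eta|$ for every vector $\eta$. The linear map
\[
\CG\eta=\one_{\Omega_N}\Pi_L\Bigl((1+\CM)^{-1}\CS\sum_j\eta_jv_j\Bigr)(t)
\]
therefore satisfies $\|\CG\|^2\prec\eps^2/(m+L)$. It has rank $O(L^d)$, so that $\|\CG\|_{\rm HS}^2\lesssim L^d\|\CG\|^2$. Denoting its columns by $\CG_j$, we obtain
\begin{align*}
\sum_j\lambda_j^2\|\CG_j\|^2&\le\|\CG\|^2\sum_{|n_j|\le L}\lambda_j^2+\|\CG\|_{\rm HS}^2\max_{|n_j|>L}\lambda_j^2\\
&\lesssim\|\CG\|^2(m+L)L^{2s}\prec\eps^2L^{2s}\;,
\end{align*}
where we used $0<2s<d-1$. This proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:rigor}]
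Choose $J$ so large that Proposition~\ref{prop:conc} holds and Proposition~\ref{prop:stab} holds with $A=\delta$. The claim follows from \eqref{e:param}, Markov's inequality and the embedding $H^d\subset\CC^{-s}$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}}

Replacing $h$ by $-h$ reverses time, so it is enough to consider $t\in[0,T]$ with $T$ an integer. By Theorem~\ref{theo:rigor} and the Borel--Cantelli lemma, almost surely $u_N$ exists on $[0,T]$ for large $N$, and $u_N-z\to0$ in $C([0,T],H^{-\alpha})$ for every $\alpha>s$.

By \eqref{e:param}, $m\to\infty$. For fixed $n$, we thus have $\omega_n-m\to0$ and $\jb n/\omega_n\to0$, so that the $n$th Fourier coefficient of $z(t)-\cos(mt)u_0$ tends to zero uniformly on $[0,T]$. It is bounded by $2\jb n^{s-d/2}(|g_n|+|h_n|)$, and these numbers are almost surely the coefficients of an element of $H^{-\alpha}$. Dominated convergence gives the first claim. The convergence $u_N\to0$ in the sense of distributions then follows from the Riemann--Lebesgue lemma.

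Finally, for $d=3$, $s=\frac12$ and $c_N=0$, equation \eqref{e:gap} reads
\[
m^2=1+\frac32\sum_{|n|\le N}\Bigl(\frac1{1+|n|^2}+\frac1{m^2+|n|^2}\Bigr)\;,
\]
so that $m$ is of order $\sqrt N$. Comparison with an integral gives, uniformly in $\mu\ge1$,
\[
\sum_{|n|\le N}\frac1{\mu^2+|n|^2}=4\pi\bigl(N-\mu\arctan(N/\mu)\bigr)+O(\log N)\;.
\]
Hence $m^2=12\pi N-3\pi^2m+O(\log N)$, which implies \eqref{e:freq}.\qed

\appendix
\section{A random matrix bound}

The following is the quadratic case of the random tensor estimate of \cite{DNY}. We recall its short proof by iteration of the non-commutative Khintchine inequality, see \cite{HP,BLNH,Kan}. For an array $H_{nn'pq}$, we write for example $\|H\|_{n'p\to nq}$ for the operator norm of the matrix with columns indexed by $(n',p)$ and rows indexed by $(n,q)$.

\begin{proposition}\label{prop:matrix}
Let $H$ be a deterministic array indexed by $|n|,|n'|\le N^C$ and $|p|,|q|\le N$, and let each of $\zeta,\zeta'$ stand for either $g$ or $h$. Then the matrix $M_{nn'}=\sum_{p,q}H_{nn'pq}\,\wick{\zeta_p\zeta'_q}$ satisfies
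\[
\|M\|\prec\max\bigl\{\|H\|_{n'pq\to n},\|H\|_{n'\to npq},\|H\|_{n'p\to nq},\|H\|_{n'q\to np}\bigr\}\;.
\]
\end{proposition}

\begin{proof}
The vectors $\zeta$ and $\zeta'$ are unitary images of subfamilies of $\xi$, and the four norms are unchanged when a unitary matrix acts on one index. We can thus assume that $M=\sum_{i,j}H_{ij}(\xi_i\xi_j-\one_{i=j})$ for matrices $H_{ij}$. If $\xi'$ is an independent copy of $\xi$, then $M$ is the conditional expectation of $\sum H_{ij}(\xi_i+\xi'_i)(\xi_j-\xi'_j)$ given $\xi$. Since $\xi+\xi'$ and $\xi-\xi'$ are independent, it suffices to bound $\sum H_{ij}\xi_i\xi'_j$.

The non-commutative Khintchine inequality \cite[Section~9.8]{Pis} states that, for matrices $B_j$ with at most $D$ rows and columns and for $\ell\ge1$,
\[
\Bigl(\E\Bigl\|\sum_j\xi_jB_j\Bigr\|^\ell\Bigr)^{1/\ell}\le C\sqrt{\ell+\log D}\,\max\Bigl\{\Bigl\|\sum_jB_jB_j^*\Bigr\|,\Bigl\|\sum_jB_j^*B_j\Bigr\|\Bigr\}^{1/2}\;.
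\]
The two quantities on the right are the squared norms of the matrices obtained by appending $j$ to the column index and to the row index respectively. Applying the inequality first in $\xi'$, and then in $\xi$ to each of these two matrices, produces the four norms in the statement.
\end{proof}

\begin{thebibliography}{BLNvH25}

\bibitem[AHR96]{AHR}
\textsc{S.~Albeverio}, \textsc{Z.~Haba}, and \textsc{F.~Russo}.
Trivial solutions for a non-linear two-space dimensional wave equation perturbed by space-time white noise.
\emph{Stochastics Stochastics Rep.} \textbf{56}, (1996), 127--160.

\bibitem[BDNY24]{BDNY}
\textsc{B.~Bringmann}, \textsc{Y.~Deng}, \textsc{A.~R. Nahmod}, and \textsc{H.~Yue}.
Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation.
\emph{Invent. Math.} \textbf{236}, (2024), 1133--1411.

\bibitem[BLNvH25]{BLNH}
\textsc{A.~S. Bandeira}, \textsc{K.~Lucca}, \textsc{P.~Nizi\'c-Nikolac}, and \textsc{R.~van Handel}.
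Matrix chaos inequalities and chaos of combinatorial type. arXiv:2412.18468.

\bibitem[Bou93]{Bou93}
\textsc{J.~Bourgain}.
Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations.~I.
\emph{Geom. Funct. Anal.} \textbf{3}, (1993), 107--156.

\bibitem[Bou96]{Bou96}
\textsc{J.~Bourgain}.
Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation.
\emph{Comm. Math. Phys.} \textbf{176}, (1996), 421--445.

\bibitem[CG19]{CG}
\textsc{C.~Collot} and \textsc{P.~Germain}.
On the derivation of the homogeneous kinetic wave equation. arXiv:1912.10368.

\bibitem[DH21]{DH}
\textsc{Y.~Deng} and \textsc{Z.~Hani}.
On the derivation of the wave kinetic equation for NLS.
\emph{Forum Math. Pi} \textbf{9}, (2021), e6.

\bibitem[DJ74]{DJ}
\textsc{L.~Dolan} and \textsc{R.~Jackiw}.
Symmetry behavior at finite temperature.
\emph{Phys. Rev. D} \textbf{9}, (1974), 3320--3341.

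\bibitem[DNY22]{DNY}
\textsc{Y.~Deng}, \textsc{A.~R. Nahmod}, and \textsc{H.~Yue}.
Random tensors, propagation of randomness, and nonlinear dispersive equations.
\emph{Invent. Math.} \textbf{228}, (2022), 539--686.

\bibitem[DPD03]{DPD}
\textsc{G.~Da~Prato} and \textsc{A.~Debussche}.
Strong solutions to the stochastic quantization equations.
\emph{Ann. Probab.} \textbf{31}, (2003), 1900--1916.

\bibitem[GKO24]{GKO}
\textsc{M.~Gubinelli}, \textsc{H.~Koch}, and \textsc{T.~Oh}.
Paracontrolled approach to the three-dimensional stochastic nonlinear wave equation with quadratic nonlinearity.
\emph{J. Eur. Math. Soc.} \textbf{26}, (2024), 817--874.

\bibitem[HP93]{HP}
\textsc{U.~Haagerup} and \textsc{G.~Pisier}.
Bounded linear operators between $C^*$-algebras.
\emph{Duke Math. J.} \textbf{71}, (1993), 889--925.

\bibitem[HRW12]{HRW}
\textsc{M.~Hairer}, \textsc{M.~D. Ryser}, and \textsc{H.~Weber}.
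Triviality of the 2D stochastic Allen--Cahn equation.
\emph{Electron. J. Probab.} \textbf{17}, no.~39, (2012), 1--14.

\bibitem[Jan97]{Jan}
\textsc{S.~Janson}.
\emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem[Kan25]{Kan}
\textsc{C.~Kaneshiro}.
A new proof of the abstract random tensor estimate by Deng, Nahmod, and Yue. arXiv:2512.02250.

\bibitem[Nua06]{Nua}
\textsc{D.~Nualart}.
\emph{The Malliavin Calculus and Related Topics}. Springer, second ed., 2006.

\bibitem[OOR20]{OOR}
\textsc{T.~Oh}, \textsc{M.~Okamoto}, and \textsc{T.~Robert}.
A remark on triviality for the two-dimensional stochastic nonlinear wave equation.
\emph{Stochastic Process. Appl.} \textbf{130}, (2020), 5838--5864.

\bibitem[OPT22]{OPT}
\textsc{T.~Oh}, \textsc{O.~Pocovnicu}, and \textsc{N.~Tzvetkov}.
Probabilistic local Cauchy theory of the cubic nonlinear wave equation in negative Sobolev spaces.
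\emph{Ann. Inst. Fourier} \textbf{72}, no.~2, (2022), 771--830.

\bibitem[OT26]{OT}
\textsc{T.~Oh} and \textsc{N.~Tzvetkov}.
On probabilistic ill-posedness. arXiv:2607.07628.

\bibitem[Pis03]{Pis}
\textsc{G.~Pisier}.
\emph{Introduction to Operator Space Theory}. Cambridge University Press, 2003.

\end{thebibliography}
\end{document}
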